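\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Universal fluctuations of open exclusion processes]{Universality of the fluctuation phase diagram for finite-range exclusion processes with open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

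\begin{abstract}
We determine the limit fluctuations of the stationary height function for asymmetric exclusion processes with finite-range jumps between two reservoirs, for every pair of reservoir densities in $(0,1)$. These processes have no known exact solution. The limits are those of open TASEP: a Brownian motion in the low and high density phases, a uniformly located shock with Brownian fluctuations on the coexistence line, and the sum of a Brownian motion and an independent excursion or meander in the maximal current phase and on its boundary.
\end{abstract}
\maketitle

\section{Introduction}

Exclusion processes coupled to reservoirs are the standard examples of phase transitions induced by a boundary \cite{Krug}. For nearest-neighbor jumps the stationary measure is a matrix product \cite{DEHP}, and its fluctuations are understood in every phase. The limit laws are expected to be shared by many driven systems. For instance, Barraquand and Le Doussal \cite{BLD} predict common stationary limits for all models of the KPZ class on an interval. We prove universality throughout the phase diagram for exclusion processes with jumps of finite range.

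Fix rates $p(k)\ge0$, supported on $1\le |k|\le R$, such that
\begin{equation}\label{eq:p}
p(k)+p(-k)>0\quad(1\le k\le R),\qquad \sum_k kp(k)=1 .
\end{equation}
Any nonzero drift can be brought to this form by a reflection and a change of the time unit. A particle at $x$ jumps to an empty site $y$ at rate $p(y-x)$. The sites $1,\dots,N$ carry occupation variables $\eta(x)\in\{0,1\}$. At every attempted jump, a site $x\le0$ is independently declared occupied with probability $\lambda$, and a site $x>N$ with probability $\rho$. This model goes back to Liggett \cite{Lig}. The case $R=1$ is open ASEP, and $p=\delta_1$ is open TASEP.

Let $\eta$ have the stationary law and put $H_N(t)=\sum_{x\le Nt}\eta(x)$. Away from the \emph{coexistence line} $\lambda=1-\rho<1/2$, the first-order limit of $H_N$ is known for general $p$ \cite{Lig,Bah}. Finer results have relied on exact formulas. Derrida, Enaud and Lebowitz \cite{DEL} found the Brownian excursion in the maximal current phase of TASEP, and \cite{BW,WWY} treat ASEP off the coexistence line. On that line the fluctuations were found by Bryc, Najnudel and Wang \cite{BNW} for TASEP, and recently by Schmid and Yang \cite{SY} for ASEP. For $R\ge2$ we know of no earlier result that gives even the first-order limit there.

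Below, $\BB,\BB'$ are standard Brownian motions, $\BB^{ex}$ is a Brownian excursion, $\BB^{me}$ is a Brownian meander, and $U$ is uniform on $(0,1)$. They are all independent.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:p} and fix $\lambda,\rho\in(0,1)$. The following limits hold in distribution in $D[0,1]$ as $N\to\infty$.
\begin{enumerate}[(i)]
\item \emph{Low and high density.} If $\lambda<1/2$ and $\lambda+\rho<1$, then
\[
N^{-1/2}(H_N(t)-\lambda Nt)\Rightarrow\sqrt{\lambda(1-\lambda)}\,\BB_t .
\]
If $\rho>1/2$ and $\lambda+\rho>1$, the same holds with $\rho$ in place of $\lambda$.
\item \emph{Coexistence line.} Let $\lambda=1-\rho<1/2$, and let $\tau_N^*$ be the first minimizer of $H_N(j/N)-j/2$ over $0\le j\le N$. Then, jointly with $\tau_N^*/N\Rightarrow U$,
\[
\frac{H_N(t)-\lambda(Nt\wedge\tau^*_N)-\rho(Nt-\tau_N^*)_+}{\sqrt N}
\Rightarrow\sqrt{\lambda(1-\lambda)}\,\bigl(\BB_{t\wedge U}+\BB'_{(t-U)_+}\bigr).
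\]
\item \emph{Maximal current.} If $\lambda\ge1/2\ge\rho$, then
\[
\frac{H_N(t)-Nt/2}{\sqrt N}\Rightarrow\frac{\BB_t+X_t}{2\sqrt2},\qquad
X_t=\begin{cases}
\BB^{ex}_t,&\lambda>1/2>\rho,\\
\BB^{me}_t,&\lambda>1/2=\rho,\\
\BB^{me}_{1-t}-\BB^{me}_1,&\lambda=1/2>\rho,\\
\BB'_t,&\lambda=1/2=\rho.
\end{cases}
\]
\end{enumerate}
\end{theorem}

The rates are fixed and need not be close to those of a solvable model. We do use the first condition in \eqref{eq:p} and the stated form of the reservoirs; other boundary mechanisms are not covered.

Since there is no formula for the stationary measure, our proof is dynamical. We join the process to TASEP by a line of generators. The sector condition of Varadhan \cite{Var} makes the dynamics analytic along this line, with bounds independent of the system size. Analytic continuation then carries tail estimates from TASEP to every $p$. These estimates show that shocks stay sharp, which gives (i) and (ii). They also bound the effect of an arbitrarily strong reservoir, which is the main obstacle in (iii).

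To identify the law in (iii) we use two-line functions. As in \cite{BZ,BNW}, they are built from the minimum of the difference of two random walks. Such a function responds to a local move only where the height profile has a valley. We show that the density of the evolving process is almost insensitive to moves at valleys, so that the difference of the two generators has no effect in the limit.

Comparison with TASEP through the sector condition was used by Quastel and Valk\'o \cite{QV} for the diffusivity. Quastel and Sarkar \cite{QS} combined it with the duality \eqref{eq:dual} to compare transition probabilities; see \cite{DZ} for a precise statement, which concerns a perturbative regime. That a shock is driven by the difference of two equilibrium currents is the picture of \cite{FF,KSKS}.

\emph{Outline.} Section \ref{sec:pre} sets up the couplings and lists the facts on TASEP that we use. Section \ref{sec:tail} extends tail estimates to general $p$. Section \ref{sec:cone} treats random walks in cones, and Section \ref{sec:comp} uses them to compare the two dynamics near $\lambda=\rho=1/2$. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

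\section{Couplings and the two-line representation}\label{sec:pre}

Positive constants $C,c$ may change from line to line. They are uniform over densities in compact subsets of $(0,1)$.

\subsection{Heights and the basic coupling}
We encode $\eta$ by $h:\{0,\dots,N\}\to\Z$, with $h(0)$ even and $h(x)-h(x-1)=1-2\eta(x)$, and we interpolate linearly. A jump from $x$ to $y>x$ raises $h$ by $2$ on $[x,y-1]\cap[0,N]$, and the opposite jump lowers it. The same conventions apply on $\Z$. If $\lambda=\rho=r$, the Bernoulli($r$) measure is stationary and carries the current $r(1-r)$. Exchanging particles with holes and reflecting space replaces $(\lambda,\rho)$ by $(1-\rho,1-\lambda)$.

In the \emph{basic coupling}, all processes use the same Poisson clock for each ordered pair of sites. A ring that involves a reservoir has a uniform mark, and the reservoir site is occupied if the mark is below its density. This coupling preserves the sitewise order when the reservoirs are ordered. When they are equal, it does not increase the number of discrepancies. There is a constant $C_0\ge2$ such that information travels a distance $d\ge C_0t$ from a given site in time $t$ with probability at most $(C_0t/2d)^{d/R}$. We call this \emph{finite speed}.

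Long jumps do not preserve the order of heights. The following substitute is related to results in \cite{BM,DZ}.

\begin{lemma}\label{lem:mono}
Let $h,h'$ be in the basic coupling on an interval $W$, and suppose that $D=(h-h')/2$ satisfies $D_0\le0$ there.
\begin{enumerate}[(i)]
\item Suppose that each end of $W$ is either declared \emph{free}, or is an end of both systems, with $\lambda\le\lambda'$ on the left and $\rho\ge\rho'$ on the right. Let $\varsigma$ be the first time that $D>0$ at a free end. Then
\[
\PP\bigl(\max\nolimits_W D_t\ge m\text{ for some }t\le T\wedge\varsigma\bigr)\le C(|W|+T)e^{-cm}.
\]
If no end is free, the term $T$ on the right can be omitted.
\item Let $W=\Z$, with finitely many discrepancies. Suppose that $D_0(x)\le-m$ at each of the $k$ sites where $D_0(x)>D_0(x-1)$. Then $D_t\le0$ for all $t$, with probability at least $1-Cke^{-cm}$.
\end{enumerate}
\end{lemma}

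\begin{proof}
Discrepancies are the up-steps and down-steps of $D$. For $W=[w,w']$ and small $\gamma>0$ put
\[
Z=e^{\gamma D(w)}+\sum_x\bigl(e^{\gamma D(x)}-e^{\gamma D(x-1)}\bigr)_+
=e^{\gamma D(w')}+\sum_x\bigl(e^{\gamma D(x)}-e^{\gamma D(x-1)}\bigr)_-.
\]
Then $Z\ge\max_We^{\gamma D}$. A ring can move one step, possibly into a reservoir, or annihilate two opposite steps. If the reservoirs differ, it can also lower $D$ by one next to an end. The formula based at the opposite end shows that this last change does not increase $Z$.

A move does not increase $Z$ if $D$ is monotone between the two sites of the ring. Otherwise there are two opposite steps within distance $R$, near $x$ say, and $Z$ increases by at most $C\gamma^2e^{\gamma D(x)}$. By \eqref{eq:p} these two steps annihilate at rate at least $c$, which lowers $Z$ by at least $(\gamma-C\gamma^2)e^{\gamma D(x)}$. For small $\gamma$ the drift of $Z$ is therefore nonpositive, apart from rings within $2R$ of a free end. Those contribute at most $C$ before time $\varsigma$. Doob's inequality gives (i). For (ii), apply it to $Z-e^{\gamma D(-\infty)}$.
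\end{proof}

\subsection{An analytic family}
Put $\eta=\lambda$ on $x\le0$ and $\eta=\rho$ on $x>N$. Let
\[
J_{x,y}f(h)=\eta(x)(1-\eta(y))\bigl(f(h^{x,y})-f(h)\bigr),
\]
where $h^{x,y}$ is the result of the jump. The generator is $\cL_1=\sum p(y-x)J_{x,y}$, and that of TASEP is $\cL_0=\sum J_{z,z+1}$. Norms and adjoints refer to the infinite measure
\[
\mu(h)\propto\Bigl(\frac{\lambda}{1-\lambda}\Bigr)^{h(0)/2}\Bigl(\frac{\rho}{1-\rho}\Bigr)^{-h(N)/2},\qquad \mu(h(0)=0)=N^{-1/2}.
\]
A direct check gives $J_{x,y}^*=J_{y,x}+\eta(y)-\eta(x)$, also when one site is in a reservoir. For $e=(x,y)$ set
\[
V_e=p(y-x)\Bigl(J_{x,y}-\operatorname{sgn}(y-x)\sum_{z\in U_e}J_{z,z+1}\Bigr),\qquad U_e=[x\wedge y,(x\vee y)-1]\cap[0,N].
\]
Then $V=\sum_eV_e=\cL_1-\cL_0$. The terms $\eta(y)-\eta(x)$ telescope, so $V_e^*$ is $V_e$ with all jumps reversed. In particular $V_e1=V_e^*1=0$.

Put $\cL_\theta=\cL_0+\theta V$. For $\theta\in[0,1]$ this generates an exclusion process, and $\cL_\theta^*-(\rho-\lambda)$ generates the same process with reversed jumps. Hence
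\begin{equation}\label{eq:eig}
\mu e^{s\cL_\theta}=\mu_s:=e^{(\rho-\lambda)s}\mu ,
\end{equation}
which is a form of the Rains identity used in \cite{EJS}.

Let $\sigma_x$ reflect $h(x)$ if $x$ is a local extremum or an endpoint, and act trivially otherwise. Write $\nabla_xf=f\circ\sigma_x-f$, $\cE_I(f)=\sum_{x\in I}\|\nabla_xf\|^2$ and $\cE=\cE_{[0,N]}$. Let $\Pi_I$ be the conditional expectation given the heights outside an interval $I$. The spectral gap of symmetric exclusion gives
\begin{equation}\label{eq:poinc}
\|f-\Pi_If\|^2\le C|I|^2\cE_I(f)
\end{equation}
if $I$ contains no endpoint or has bounded length. The operator $V_e$ commutes with functions of the heights outside $U_e$, so $V_e\Pi_{U_e}=\Pi_{U_e}V_e=0$. This gives the sector bound
\begin{equation}\label{eq:sector}
|\langle f',V_ef\rangle|\le C\,\cE_{U_e}(f')^{1/2}\cE_{U_e}(f)^{1/2}.
\end{equation}
Let $G_\theta=\cL_\theta-(\rho-\lambda)/2$. By \eqref{eq:p} and \eqref{eq:eig},
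\begin{equation}\label{eq:coerc}
-\operatorname{Re}\langle f,G_\theta f\rangle\ge c\,\cE(f)
\end{equation}
for $\theta\in[0,1]$. By \eqref{eq:sector} this persists in a convex complex neighborhood $\cU$ of $[0,1]$ that does not depend on $N$. Thus $e^{sG_\theta}$ is a contraction for $\theta\in\cU$. If $\lambda=\rho$, the same argument applies to functions of $\eta$ under the Bernoulli measure.

\subsection{Facts on TASEP}
Let $T_x$ replace $h(x)$ by the minimum of its neighbors plus one, and let $\widehat T_x$ replace it by their maximum minus one. TASEP applies $T_x$ at rate $1$ in the bulk and at rates $\lambda,1-\rho$ at the ends. It preserves the order of heights exactly. Also,
\begin{equation}\label{eq:dual}
\min(T_xh-g)=\min_{y\ne x}(h-g)(y)=\min(h-\widehat T_xg).
\end{equation}
Put $a=(1-\lambda)/\lambda$ and $b=\rho/(1-\rho)$. We say that the reservoirs have \emph{parameters} $(\su,\sv)$ if $a=e^{-\su/\sqrt N}$ and $b=e^{-\sv/\sqrt N}$. We use the following known results.

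\begin{enumerate}[(F1)]
\item \cite{BZ} Take two independent fair Bernoulli sequences, let $s$ be the difference of their partial sums, and reweight by $a^{-\min s}b^{s_N-\min s}$. The first sequence is then stationary for TASEP. The profile $(h(0)-h(N\cdot))/\sqrt N$ converges in $C[0,1]$ to $(\BB+X)/\sqrt2$ in the following cases. For parameters $(\su,\sv)$, $X$ is a Brownian motion reweighted by $\exp\{((\su+\sv)\min X-\sv X_1)/\sqrt2\}$. For $(\lambda,\rho)=(1,0)$ it is an excursion, and for $(1,1/2)$ a meander \cite{DEL,BW}; tightness in these two cases follows from \cite{Igl,Kai}.
\item \cite{DEHP,USW} For $a,b\in[0,1]$ with $ab<1$, the stationary current is $Z_{N-1}/Z_N$, where
\[
Z_N=\int_0^\pi\frac{(2+2\cos z)^N\sin^2z}{|1-ae^{iz}|^2|1-be^{iz}|^2}\,dz .
\]
\item \cite{Sch,SS} For fixed $\lambda\ge1/2\ge\rho$, the total variation mixing time is $O(N^{3/2})$.
\item \cite{EJS,LS} For stationary TASEP on $\Z$ with density $r$, let $v=1-2r$, let $h_0(0)=0$, and let $Q_t$ be a second class particle started at $0$. For $t,u\ge1$,
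\[
\PP\bigl(|h_t(vt)-\EE h_t(vt)|>ut^{1/3}\bigr)+\PP\bigl(|Q_t-vt|>ut^{2/3}\bigr)\le Ce^{-cu}.
\]
\item \cite{DJLS,FM} For $r<r'$ there is a stationary coupled pair $\xi\le\xi'$ on $\Z$ with Bernoulli marginals of densities $r,r'$. For each $x$, the restriction of $\xi$ to $(x,\infty)$ is independent of the restriction of $\xi'$ to $(-\infty,x]$.
\end{enumerate}

\section{An extension of the tail estimates for TASEP}\label{sec:tail}

\begin{lemma}\label{lem:transfer}
There is $\beta>0$, depending only on $\cU$, with the following property. Let $F$ be entire on $\mathbb C^n$, and put $F_S(\theta)=F(\theta\ind_S)$ for $S\subset\{1,\dots,n\}$. Suppose that $|F_S|\le1$ on $\cU$ for all $S$, and that $|F_S|\le\ep$ on $[0,1]$ when $|S|\le k$. Then
\[
|F(\theta,\dots,\theta)|\le\bigl(2(2n+1)^k\ep^\beta+2^{-k}\bigr)^\beta,\qquad\theta\in[0,1].
\]
\end{lemma}

\begin{proof}
Fix a closed disc in $\cU$ centered at $0$. By the two-constants theorem, $|F_S|\le\ep^\beta$ on it when $|S|\le k$. Up to order $k$, the Taylor series of $F(\theta,\dots,\theta)$ agrees with that of
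\[
\sum_{|S|\le k}\ \sum_{S'\subset S}(-1)^{|S\setminus S'|}F_{S'}(\theta).
\]
This sum has at most $(2n+1)^k$ terms. Cauchy's estimates therefore bound $|F(\theta,\dots,\theta)|$ by $2(2n+1)^k\ep^\beta+2^{-k}$ on the disc of half the radius. Apply the two-constants theorem again.
\end{proof}

Consider the stationary process on $\Z$ with rates $p$ and density $r$. With $v=1-2r$, put $\bar h_t(y)=h_t(y)-h_0(0)-vy-t(1-v^2)/2$.

\begin{proposition}\label{prop:tails}
For $t,u\ge1$ and $m=|v|t+t^{2/3}$,
\begin{align}
\PP\bigl(|\bar h_t(vt)|>ut^{1/3}\bigr)&\le Ce^{-cu^{1/3}},\label{eq:T1}\\
\PP\Bigl(\sup_{s\le t,\,|y|\le m}|\bar h_s(y)|>u\sqrt m\Bigr)&\le Ce^{-u^{c}},\label{eq:sup}\\
\PP\bigl(|Q_t-vt|>t^{3/4}\bigr)&\le Ce^{-t^{c}}.\label{eq:T2}
\end{align}
\end{proposition}

\begin{proof}
By finite speed we may apply Lemma \ref{lem:transfer} on a segment centered at the origin with $\lambda=\rho=r$, and let its length tend to infinity. Cut $[0,t]$ into $n$ equal pieces and use $\cL_{\theta_i}$ on the $i$th piece. For $\theta_i\in[0,1]$ the Bernoulli measure and the mean current are unchanged.

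We show that the probability in \eqref{eq:T1} is at most $e^{-\beta u^{1/3}/2}$ for $u\ge u_0$ and all $\theta\in[0,1]$, by induction on $\lfloor\log_2t\rfloor$. For $u\ge Ct^{2/3}$ this is a Poisson estimate. Otherwise take $k=\lfloor u^{1/3}\rfloor$ and $n=\lfloor cu^{3/2}\rfloor\in[2,t]$. Put $z=ut^{1/3}/4$. Let $h_0(0)$ be uniform on the even points of $[-z,z]$, and let $F$ be the probability that $h_t(vt)$ is more than $3z$ from its mean. Then $F$ lies between $\PP(|\bar h_t(vt)|>4z)$ and $\PP(|\bar h_t(vt)|>2z)$. Also $1-F$ is a matrix element of a product of contractions, between two vectors whose norms have bounded product. So $|F_S|\le C$ on $\cU$.

If $|S|\le k$, then $\bar h_t(vt)$ is a sum of at most $k+1$ TASEP increments and $k$ increments of duration $t/n$. One of them must exceed $2z/(2k+1)$. By (F4) and the induction hypothesis, applied with $cun^{1/3}/k\ge cu^{7/6}$, we get $F_S\le Ck\exp(-cu^{7/18})$ on $[0,1]$. Since $k\log n=o(u^{7/18})$, Lemma \ref{lem:transfer} gives $F\le C2^{-\beta k}$. This closes the induction if $u_0$ is large. Dyadic chaining, with \eqref{eq:T1} along characteristics and Bernoulli increments in space, gives \eqref{eq:sup}.

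For \eqref{eq:T2}, fix $x$ with $t^{3/4}<|x-vt|\le Ct$ and take
\[
F=\operatorname{Cov}(\eta_t(x),\eta_0(0))=r(1-r)\PP(Q_t=x),\qquad n=\lceil t\rceil,\quad k=\lfloor t^{1/100}\rfloor .
\]
Let $|S|\le k$. By (F4), finite speed and a union bound over starting sites, $Q$ deviates from speed $v$ by at most $t^{0.7}$ on each of the $2k+1$ stretches, except with probability $\exp(-ct^{1/30})$. Apply Lemma \ref{lem:transfer} and sum over $x$.
\end{proof}

The next bound holds for all initial conditions and all reservoirs. It is what allows us to treat a fixed $\lambda>1/2$.

\begin{proposition}\label{prop:growth}
Let $I\subset[0,N]$ have length $\ell\ge1$, and let $T\ge1$. The positive parts of
\[
\ell^{-1/2}\sup_{0\le t\le T\ell^{3/2}}\bigl(\max_Ih_t-t/2-\max_Ih_0\bigr),\qquad
\ell^{-1/2}\sup_{\ell^{3/2}\le t\le T\ell^{3/2}}\bigl(\max_Ih_t-t/2-\min_Ih_0\bigr)
\]
have moments of every order bounded uniformly in $N,I,h_0,\lambda,\rho$.
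\end{proposition}

\begin{proof}
Let $[a_t,b_t]\subset[0,N]$, $0\le t\le\ell^{3/2}$, have length in $[\ell,3\ell]$, with ends moving linearly at speed at most $3\ell^{-1/2}$. Suppose that $h_0\le0$ on $[a_0,b_0]$. We claim that
\begin{equation}\label{eq:trap}
h_t\le t/2+2K^2\sqrt\ell\ \text{ throughout this trapezoid, with probability at least }1-Ce^{-K^c}.
\end{equation}
This gives the first assertion. For the second, start at a minimizer of $h_0$ and apply \eqref{eq:trap} along nested intervals of lengths $2^{-j}\ell$. The durations sum to less than $\ell^{3/2}$, and the errors form a geometric series.

By a Poisson bound for $K\ge\ell$ and a change of $c$, it suffices to prove \eqref{eq:trap} for large $K\le\ell^{1/10}$. Define
\[
\phi(t,y)=t/2+K^2(\sqrt\ell+t/\ell)-4K\ell^{1/4}\bigl((y-a_t)^{1/4}+(b_t-y)^{1/4}\bigr).
\]
Then $\phi(0,\cdot)\ge K^2\sqrt\ell/2$. We exclude a first point $(t,x)$ of the trapezoid at which $h\ge\phi$. Put $\ep_0=1/(10C_0)$.

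\emph{Steep points.} Suppose that $\phi_y(t,x)\le-(1-\ep_0)$; positive slopes are symmetric. Let $\tau=\ell^{1/6}$. By finite speed, with probability $1-Ce^{-\ell^c}$ no hole in the region travels $C_0\tau$ in time $\tau$. Counting the holes that can cross $x$ gives
\[
h_t(x)\le h_{(t-\tau)_+}(x+C_0\tau)+C_0\tau .
\]
The steep region has width at least $c\ell^{1/3}\gg\tau$. So for $t\ge\tau$ the right side is at most $\phi(t,x)-\tau/2+3\ep_0C_0\tau<\phi(t,x)$. For $t<\tau$ it is at most $C_0\tau<\phi(t,x)$.

\emph{Other points.} For points at distance of order $d$ from the nearer end, with $d$ dyadic, put
\[
\omega=K\ell^{1/4}d^{-3/4}\le C,\qquad M=K^{1/2}(\ell/d)^{1/8},\qquad \tau=M\omega^{-3},\qquad w=M^2\omega^{-2}=d/M^2 .
\]
Here $|\phi_y|\le C\omega$, and $s:=\phi_t-(1-\phi_y^2)/2$ lies between $c\omega^2$ and $C\omega^2$. Thus $s\tau\asymp\sqrt w$. On a box $[t_0,t_0+2\tau]\times[y_0-w,y_0+w]$, the function $\phi$ is affine up to an error $O(\sqrt w/M)$. We freeze $s$ and $v=\phi_y$ at $(t_0,y_0)$.

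Fix a continuous $\chi\ge1/4$ on $[-1,1]$ that equals $1/4$ on $[-1/2,1/2]$ and $3$ at $\pm1$. At time $t_0$ start a process $h'$ on $\Z$, with the same clocks, from a fresh Bernoulli profile of slope $v$. Condition this profile to lie within $s\tau/10$ of $\phi(t_0,y)+s\tau\chi((y-y_0)/w)$ on the base of the box. With a suitable additive constant, this event has probability at least $c$.

Since $|v|\tau+\tau^{2/3}\le Cw/M$, \eqref{eq:sup} shows that $h'$ grows at rate $(1-v^2)/2$ throughout the box up to an error $s\tau/10$, except with probability $Ce^{-M^c}$. Then $h'>\phi$ on the base and sides, while $h'\le\phi-s\tau/2$ on the cell $[t_0+\tau,t_0+2\tau]\times[y_0-w/2,y_0+w/2]$. By Lemma \ref{lem:mono}(i), the first point with $h\ge\phi$ is not in this cell, except with further probability $C(w+\tau)e^{-cM/\omega}\le Ce^{-cM}$. For cells with $t\le\tau$, take $t_0=0$ and replace $1/4$ by $-1$ in $\chi$; the initial margin keeps $h'_0\ge h_0$.

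Each scale needs at most $M^C$ cells. Summing $M^Ce^{-M^c}$ over the scales proves \eqref{eq:trap}.
\end{proof}

\section{An auxiliary result for random walks in cones}\label{sec:cone}

Let $\Sigma$ be a centered random walk with bounded steps and nondegenerate covariance. Let $\alpha$ be the degree of the positive harmonic function of the corresponding Brownian motion in the orthant. By \cite{DW}, from a fixed point deep in the orthant the walk survives $m$ steps with probability $\asymp m^{-\alpha/2}$, and its conditional position divided by $\sqrt m$ has a limit law with positive density. Requiring it first to pass $(z,\dots,z)$ at time $\lceil z^2\rceil$ shows that
\begin{equation}\label{eq:cone}
\PP(\text{all coordinates of }\Sigma\text{ stay above }-z\text{ for $m$ steps})\le C(1+z)^\alpha m^{-\alpha/2}.
\end{equation}
The bound persists with a weight $\exp(C\max_{k\le m}|\Sigma_k|/\sqrt m)$. Indeed, if this maximum exceeds $u\sqrt m$, then for some $j$ the walk oscillates by $cu2^{-j/4}\sqrt m$ during $(2^{-j-1}m,2^{-j}m]$. That event has probability at most $C\exp(-cu^22^{j/2})$ and is independent of survival up to time $2^{-j-1}m$.

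For independent simple random walks, the ordering $x_1>x_2\vee x_3$ is a wedge of angle $2\pi/3$, so $\alpha=3/2$.

\begin{lemma}\label{lem:four}
The ordering $x_0>x_1>x_2\vee x_3$ has exponent $\alpha_*>4$.
\end{lemma}

\begin{proof}
For $j=0,1$ let $s_j=2x_j-x_2-x_3$ and $w_j=s_j+i\sqrt3(x_2-x_3)$. In the cone $|\arg w_j|<\pi/3$, and $k_j=\operatorname{Re}w_j^{3/2}$ is positive and harmonic. The logarithmic derivatives of $k_j$ in the real and imaginary directions are $m_j$ and $-m_jt_j$, where
\[
m_j=\frac{3}{2(2s_j-|w_j|)},\qquad t_j=\tan\tfrac12\arg w_j .
\]
Put $z=t_0t_1\in[0,1/3)$, so that $(|w_0|-|w_1|)/(s_0-s_1)=(1-z)/(1+z)$. The function $\Psi=(x_0-x_1)k_0k_1$ has degree $4$, and
\[
\frac{\Delta\Psi}{\Psi}=4m_0m_1\Bigl(1+3z-2\,\frac{m_0^{-1}-m_1^{-1}}{s_0-s_1}\Bigr)
=-\frac43\,m_0m_1\frac{1-9z^2}{1+z}<0 .
\]
Modulo translations the cone is three-dimensional. On its spherical section, $-\Delta_{S^2}\Psi=(20+q)\Psi$ with $q>0$. Hence $\int|\nabla f|^2\ge\int(20+q)f^2$ for $f\in H^1_0$. The first eigenvalue $\alpha_*(\alpha_*+1)$ therefore exceeds $20$.
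\end{proof}

Fix $0<\kappa<\min\{1/100,(\alpha_*-4)/(11+5\alpha_*)\}$. For large $n$ put $\vartheta=n^{\kappa-1/2}$. Let $Y$ be a two-sided walk with steps $\pm1$, with $Y(0)=0$ and upward drift $8\vartheta$ in both directions away from $0$. We say that $h$ has an \emph{$(n,m)$-valley} at $x$ if $\dist(x,\{0,N\})\ge n^3+m$ and
\begin{gather*}
\max_{|y|\le n}|h(x+y)-h(x)|\le n^{1/2+\kappa}-m,\\
\PP\bigl(Y(y)\ge h(x+y)-h(x)-m\text{ for all }|y|\le n\bigr)\le n^{-5/2-7\kappa}.
\end{gather*}
Valleys are \emph{stable}: if $x$ and the heights within $2n$ of $x$ are changed by at most $d\le m/4$, an $(n,m)$-valley remains an $(n,m-4d)$-valley.

\begin{lemma}\label{lem:replica}
Let $h,g,g'$ be independent simple random walks on $[0,N]$, pinned to $0$ at $x$. Let $\Theta=\exp\{C(\osc h+\osc g+\osc g')/\sqrt N\}$. Then
\[
\EE[\Theta;\ h\ge g\vee g'-2]\le C'(1+x)^{-3/4}(1+N-x)^{-3/4}.
\]
If $2n^3\le x\le N-2n^3$ and we also require that $h$ have no $(n,2n^\kappa)$-valley at $x$, the bound gains a factor $n^{-\kappa}$.
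\end{lemma}

\begin{proof}
The first bound is the weighted form of \eqref{eq:cone} on each side of $x$. For the second, apply it beyond distance $n$ from $x$. It remains to bound by $Cn^{-\kappa}$ the expectation of $(1+z)^3$ on the event that the ordering holds within distance $n$ and there is no valley. Here $z$ is the largest absolute value of the three walks within that distance. The part $z>n^{1/2+\kappa}/2$ is negligible. By Markov's inequality the rest is at most
\[
Cn^{3/2+3\kappa}\,n^{5/2+7\kappa}\,\PP\bigl(Y+2n^\kappa\ge h\ge g\vee g'-2\text{ for $n$ steps}\bigr)^2 .
\]
Keep only the first $n^{1-3\kappa}$ steps. There the density of $Y$ with respect to the simple walk is at most $2$, outside an event of probability $Ce^{-n^c}$. By \eqref{eq:cone} the display is at most $Cn^{4-\alpha_*+(10+5\alpha_*)\kappa}\le Cn^{-\kappa}$.
\end{proof}

\section{Comparison with TASEP near the triple point}\label{sec:comp}

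Define the rescaled height
\[
\fh(t,y)=N^{-1/2}\bigl(h_{tN^{3/2}}(yN)-tN^{3/2}/2\bigr),\qquad y\in[0,1].
\]
A \emph{tube law} is the uniform law on the height functions whose rescaling lies within a fixed positive distance of a fixed continuous function. In this section the reservoirs have fixed parameters $\su,\sv\ge0$ with $\su+\sv>0$.

\begin{proposition}\label{prop:comp}
Start the process with rates $p$ and TASEP from the same tube law. For each $t>0$ the two laws of $\fh(t,\cdot)$ are tight in $C[0,1]$, and their Prokhorov distance tends to $0$.
\end{proposition}

\subsection{Moves at a valley are forgotten}
Let $B$ be an interval of length $n^2$, and write $kB$ for its concentric dilation. Let $V_B$ be the sum of the $V_e$ with $U_e\cap3B\ne\emptyset$, and let $P^B_t$ be generated by $G_\theta^*-\theta V_B^*$. There is $\theta_0>0$ such that for $\theta\in[0,\theta_0]$ this generator satisfies \eqref{eq:coerc}, and $e^{(\lambda-\rho)t/2}P^B_t$ is the semigroup of an exclusion process. On $3B$ this process applies the maps $\widehat T_x$. It multiplies $\mu$ by $e^{(\lambda-\rho)t}$. We take $N$ so large in terms of $n$ that these exponential factors are at most $2$.

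\begin{lemma}\label{lem:key}
For large $n$ and $n^{3/2}\le t\le2n^{3/2}$,
\[
\sum_{x\in B}\bigl\|\ind_{\{(n,2)\text{-valley at }x\}}\nabla_xP_t^Bf\bigr\|^2\le Cn^{-\kappa}\sum_ye^{-\dist(y,B)/n^2}\|\nabla_yf\|^2 .
\]
\end{lemma}

\begin{proof}
Let $X^h$ be the state at time $t$ started from $h$, in the basic coupling. Fix $h$ with a valley at $x$. Put $\ell=n^{1+\kappa}$, split $B$ into intervals of length at most $\ell$, and let $I$ be the one containing $x$. The statements in Steps 1 and 2 hold on an event $\Omega$ with $\PP(\Omega^c)\le n^{-100}$, uniformly in $h$.

\emph{Step 1: survival is unlikely.} By finite speed, $X^h$ and $X^{\sigma_xh}$ agree outside $2B$. By \eqref{eq:dual}, for $z\in2B$,
\[
X^h(z)=\max_y\bigl(h(y)-A^z(y)\bigr),
\]
where $A^z$ is TASEP on $\Z$ started from $|\cdot-z|$ and run with the clocks in reverse order. Call $x$ \emph{pivotal} for $z$ if $\sigma_x$ changes this maximum. In that case $(h-A^z)(x)$ is within $2$ of the maximum.

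We compare $A^z$ with stationary profiles, as in \cite{BBS}. Let $\xi^b$ be stationary with density $1/2+b$, run with the same reversed clocks. The configuration of $A^z$ dominates $\xi^b$ to the left of the second class particle of $\xi^b$ started at $z$, and is dominated by $\xi^b$ to its right. By (F4), for $b\in\{\pm\vartheta,\pm4\vartheta\}$ that particle ends within $n^{1+\kappa/2}$ of $z-2bt$.

If $z\ge x+6\ell$, the choice $b=\vartheta$ gives $A^z(x+n)-A^z(x)\le-\frac32n^{1/2+\kappa}$. Since $h$ has a valley, $x$ is not pivotal for $z$. The case $z\le x-6\ell$ is symmetric.

If $|z-x|<6\ell$, the configuration of $A^z$ lies between $\xi^{-4\vartheta}$ and $\xi^{4\vartheta}$ on $[x-\ell,x+\ell]$. Take this pair as in (F5). Use the first to the right of $x$ and the second to the left. This gives $A^z(x+y)-A^z(x)\le Y(y)$ for $|y|\le n$, with a single copy of $Y$. Let $\cS(h)$ be the set of $x'\in I$ that are pivotal for some $z$ with $|z-x'|<6\ell$. The definition of a valley gives
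\begin{equation}\label{eq:surv}
\PP(x\in\cS(h),\ \Omega)\le n^{-5/2-7\kappa}.
\end{equation}

\emph{Step 2: there are few pivotal sites.} The discrepancies of $\xi^{\pm4\vartheta}$ cut $I$ into at most $Cn^{1/2+2\kappa}$ stretches. On each stretch, every relevant $A^z$ differs by a constant from the height function $A$ of $\xi^{-4\vartheta}$. A pivotal local maximum of $h$ is the unique maximizer of $h-A$ on its stretch. A pivotal local minimum is a maximizer. At a local minimum of $h$, the next step of $h-A$ is upward with conditional probability at least $1/3$. A union bound over starting points therefore shows that no stretch has more than $n^\kappa$ such ties. Hence $|\cS(h)|$ and $|\cS(\sigma_xh)|$ are at most $K:=n^{1/2+4\kappa}$.

\emph{Step 3: summation.} Let $I'$ be the $6\ell$-neighborhood of $I$ and let $\tilde f=f-\Pi_{I'}f$.On $\Omega$ the two final states agree outside $I'$, and they agree everywhere unless $x\in\cS(h)$, which is equivalent to $x\in\cS(\sigma_xh)$. Apply Cauchy--Schwarz with \eqref{eq:surv}, and use the $\sigma_x$-invariance of $\mu$. The contribution of $\Omega$ to the sum over $x\in I$ is at most
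\[
Cn^{-5/2-7\kappa}\int\EE\bigl[\tilde f(X^h)^2\,|\cS(h)|;\ |\cS(h)|\le K\bigr]\,d\mu
\le Cn^{-5/2-7\kappa}K\ell^2\cE_{I'}(f)=Cn^{-\kappa}\cE_{I'}(f),
\]
by \eqref{eq:poinc}.

On $\Omega^c$, suppose first that the two states differ only within $n^2$ of $x$. The same argument with $\Pi_{3B}$ gives $Cn^{-90}\cE_{3B}(f)$. In any case the states differ by $\pm2$ on a single interval. If that interval reaches exactly to distance $d>n^2$, flip its sites one at a time and sum over all possible intervals and orders of flips determined by the slopes. This costs $C^d\cE_{[x-d,x+d]\cap[0,N]}(f)$, while the event has probability at most $(Ct/d)^{d/R}$. The sum over $d$ is negligible.
\end{proof}

Given $n_1<\dots<n_k$, let $E_j(x)$ be the set of $h$ that have an $(n_i,n_i^\kappa/j)$-valley at $x$ for every $i\ge j$. Thus $E_{k+1}(x)$ is the whole space.

\begin{lemma}\label{lem:noenergy}
For every $\ep>0$ there are $t_1$ and $n_1<\dots<n_k$, with $\sum n_i^{-\kappa}\le\ep$, such that for large $N$ and every $f_0$,
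\[
\int_{t_1}^\infty\sum_x\bigl\|\ind_{E_1(x)}\nabla_xe^{sG_1^*}f_0\bigr\|^2ds\le\ep\|f_0\|^2 .
\]
\end{lemma}

\begin{proof}
Let $f_s=e^{sG_\theta^*}f_0$ and $e_j(s)=\sum_x\|\ind_{E_j(x)}\nabla_xf_s\|^2$. By \eqref{eq:coerc}, $\int_0^\infty\cE(f_s)\,ds\le C\|f_0\|^2$ for $\theta\in\cU$. The integral $\int_{t_1}^\infty e_1$ is the squared norm of an analytic Hilbert-valued function of $\bar\theta$. By the two-constants theorem it suffices to make it arbitrarily small for $\theta\in[0,\theta_0]$.

Fix $j$, and write $n=n_j$ and $\tau=n^{3/2}$. Partition the segment into blocks $B$ of length $n^2$. Only blocks far from the ends can contain a valley. Let $F_B$ be the set of $h$ such that every height function equal to $h$ outside $4B$ belongs to $\bigcap_{z\in4B}E_{j+1}(z)$. For $t\le s\le t+2\tau$, Duhamel's formula reads
\[
f_s=P^B_{s-t}f_t+\theta\int_t^sP^B_{s-r}V_B^*(\ind_{F_B}f_r)\,dr+\theta\int_t^sP^B_{s-r}(\ind_{F_B^c}V_B^*f_r)\,dr .
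\]
Lemma \ref{lem:key} controls the first term for $s\ge t+\tau$. By \eqref{eq:sector} and \eqref{eq:coerc}, the time-integrated energy of the second term is at most
\[
C\theta^2\int_t^{t+2\tau}\sum_{z\in4B}\|\ind_{F_B}\nabla_zf_r\|^2dr,
\]
with $C$ independent of all the scales.

For the third term, choose $n_{j+1}$ large in terms of $n_j$ and $k$. Let $x\in B$, and start from $h\in E_j(x)$ or from $\sigma_xh$. Except with probability $n^{-10}$, for every $i>j$ the heights within $3n_i$ of $x$ change by at most $n_i^{\kappa/2}$ in time $2\tau$. By stability the process then stays in $F_B$. Cauchy--Schwarz bounds the contribution of this term by $C\tau^2|B|^2n^{-10}\int_t^{t+2\tau}\cE_{4B}(f_r)\,dr$.

Summing over $B$ gives
\[
\int_{t+\tau}^{t+2\tau}e_j\le Cn^{-\kappa}\Bigl(\tau\cE(f_t)+\int_t^{t+2\tau}\cE(f_r)\,dr\Bigr)+C\theta^2\int_t^{t+2\tau}e_{j+1}.
\]
Put $t_{k+1}=0$ and $t_j=t_{j+1}+2\tau$, and integrate over $t\ge t_{j+1}$. If $\theta_0$ is a small enough constant, we get
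\[
\int_{t_j}^\infty e_j\le Cn_j^{-\kappa}\|f_0\|^2+\frac12\int_{t_{j+1}}^\infty e_{j+1}.
\]
Hence $\int_{t_1}^\infty e_1\le C(n_1^{-\kappa}+2^{-k})\|f_0\|^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:comp}}
Under a tube law, $\eta$ has bounded density with respect to Bernoulli($\lambda$). A process started from the latter is sandwiched between the stationary Bernoulli processes of densities $\rho$ and $\lambda$. So $\fh(t,\cdot)-\fh(t,0)$ is tight.

Put $T=tN^{3/2}$. Let $g_0$ have a tube law, shifted up by the even integer nearest to $T/2$. Let $g$ evolve by the maps $\widehat T_x$ at the TASEP rates, so that $-g$ is an open TASEP. For a smooth $F$ with compactly supported derivative, define the two-line function
\[
\Phi_s(h)=\EE F\bigl(N^{-1/2}\min(h-g_{T-s})\bigr).
\]
By \eqref{eq:dual}, $\Phi_s=e^{(T-s)\cL_0}\Phi_T$.

We know two positive solutions of the forward equation for $-g$. One is \eqref{eq:eig}. The other is the measure in (F1) times counting measure on the height at $0$. Up to constants and a vertical shift, both dominate the initial law, and hence the law at all times. With $q=(\su+\sv)/2$ and $y=(g(0)-s/2)/\sqrt N$, this gives
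\[
\PP(g_{T-s}=g)\le CN^{-1/2}2^{-N}e^{C\osc g/\sqrt N}\min(1,e^{-qy}).
\]
Here we used $\log\frac{\lambda(1-\rho)}{\rho(1-\lambda)}=4(\lambda-\rho)+O(N^{-3/2})$. The weight $\mu_s(h)$ obeys the same bound with $e^{qy}$ in place of the minimum.

Flipping $h$ at $x$ changes $F(N^{-1/2}\min(h-g))$ by at most $CN^{-1/2}$. It changes it only if $(h-g)(x)\le\min(h-g)+2$ and $|\min(h-g)|\le C\sqrt N$. Square, use two independent copies of $g$, and sum over the heights at $0$. Since $\int e^{qy}\min(1,e^{-qy})^2dy<\infty$, Lemma \ref{lem:replica} gives, uniformly in $s\le T$,
\begin{equation}\label{eq:Phi}
\cE(\tilde\Phi_s)\le CN^{-3/2},\qquad
\sum_x\|\ind_{E(x)^c}\nabla_x\tilde\Phi_s\|^2\le(C\ep+o(1))N^{-3/2}.
\end{equation}
Here $\tilde\Phi_s=e^{(\rho-\lambda)s/2}\Phi_s$, and $E(x)$ is the event of an $(n_i,2n_i^\kappa)$-valley at $x$ for every scale of Lemma \ref{lem:noenergy}.

The initial density $f_0$ with respect to $\mu$ has bounded norm. With $f_s=e^{sG_1^*}f_0$, the two expectations of $\Phi_T(h_T)$ differ by $\int_0^T\langle f_s,V\tilde\Phi_s\rangle\,ds$. Let $F_e$ be the set of $h$ all of whose modifications on $U_e$ lie in $\bigcap_{z\in U_e}E_1(z)$. By stability, $E(z)\subset F_e$ for $z\in U_e$. Write
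\[
\langle f_s,V_e\tilde\Phi_s\rangle=\langle\ind_{F_e}f_s,V_e\tilde\Phi_s\rangle+\langle f_s,V_e(\ind_{F_e^c}\tilde\Phi_s)\rangle .
\]
By \eqref{eq:sector}, Lemma \ref{lem:noenergy} and \eqref{eq:Phi}, the integral is $O(\sqrt\ep)+o(1)$; the times $s\le t_1$ contribute $O(N^{-3/4})$. So it tends to $0$.

Now shrink the tube of $g_0$ around a continuous function $\psi$. The two laws of $\min(\fh(t,\cdot)-\psi)$ then have the same subsequential limits. These laws are tight, from above by Proposition \ref{prop:growth} and from below by domination with $\mu_T$. As $\psi$ varies, they determine a law on $C[0,1]$. \qed

\section{Proof of the main result}\label{sec:proof}

We first show that a front of discrepancies retreats at linear speed. One such front gives part (i). Two opposing fronts give a sharp shock and part (ii). For part (iii) we squeeze the stationary process between two open TASEPs.

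Until Section \ref{sec:MC}, put $\ell=N^{1/10}$ and $\tau=\ell^{3/5}$. An event is \emph{overwhelmingly likely} if it fails with probability at most $Ce^{-N^c}$. We freely intersect polynomially many such events. Let $\xi^r$ be the stationary process with both reservoirs equal to $r$, and let $h^r$ be its height function.

\subsection{Retreat of a front}
Let $\lambda<1/2$, and let $\eta$ be coupled to $\xi^\lambda$ with the same left reservoir. Suppose that either $\eta\ge\xi^\lambda$ and $0<d<1-2\lambda$, or $\eta\le\xi^\lambda$ and $0<d<\lambda$. Let $A_t(x)$ count the discrepancies in $[1,x]$, and put
\[
\varphi(z)=\int_0^d(z-r\ell)_+\,dr .
\]
This function is convex, vanishes for $z\le0$, and has slope $d$ for $z\ge d\ell$.

\begin{lemma}\label{lem:front}
There is $c_1\in(0,1)$ such that the following is overwhelmingly likely, for given $t$, $a$ and $x\in[4C_0\tau,N-4C_0\tau]$. If $A_t\le\varphi(\cdot-a)$ on $W=[x-3C_0\tau,x+3C_0\tau]$, then
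\[
A_{t+\tau}(x)+k\le\varphi(x-a-c_1\tau),
\]
where $k$ is the number of discrepancies that exit on the left during $[t,t+\tau]$.
\end{lemma}

\begin{proof}
We treat $\eta\ge\xi^\lambda$ and put $\ep=(1-2\lambda-d)/8$. The other case is the same, with the speeds $1-2\lambda+2r$ in place of $1-2\lambda-2r$ below. By finite speed we may work on $\Z$, keep only the discrepancies in $W=[y_0,y_1]$, and count those to its left by an additive constant. We may assume $y_1>a$.

Write $\xi^\lambda_t(y)=\ind\{u_y<\lambda\}$ with independent uniform $u_y$. Define $\eta'$ by adding a particle at each $y\in W$ whose \emph{level} $r=u_y-\lambda$ lies in $(0,\varphi'(y-a+2\ep\tau))$. Let $A'$ count these particles, with additive constant $\lceil\varphi(y_0-a+2\ep\tau)\rceil$. Their mean number is $O(m)$, where $m=\tau\varphi'(y_1-a+2\ep\tau)\ge c\ell^{1/5}$. All counts below are overwhelmingly likely to be within $m^{2/3}$ of their means.

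At sites $y>a$ of $W$ we have $\varphi(y-a+2\ep\tau)-\varphi(y-a)\ge cm$, so $A_t-A'_t\le-cm$ there. Every discrepancy of $\eta$ is at such a site. By Lemma \ref{lem:mono}(ii), $A\le A'$ at all later times.

Add the particles in increasing order of level. The particle of level $r$ is then a single second class particle. Within distance $C_0\tau$ of the sites that can reach $x$, its environment is a product measure with densities $\lambda+r+O(\tau/\ell)$. Since $\tau^3/\ell^2\to0$, this measure has bounded $L^2$ density with respect to Bernoulli($\lambda+r$). By \eqref{eq:T2}, the particle moves right by at least $(1-2\lambda-2r-\ep)\tau$. So $A'_{t+\tau}(x)$ is bounded by a count whose mean, up to rounding, is
\[
\int_0^d\bigl(x-a-r\ell-(1-2\lambda-2r-3\ep)\tau\bigr)_+dr\le\varphi(z),\qquad z=x-a-5\ep\tau .
\]
To see the inequality, note that the integrand is positive on an interval $[0,d']$, over which $2r$ has average at most $d$. If $z<0$, the count is zero. If $z\ge0$, its fluctuation is less than $\varphi(z+\ep\tau)-\varphi(z)$, which is at least $cm$. Take $c_1=4\ep$.
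\end{proof}

\subsection{Low and high density phases}
By symmetry we may assume $\lambda<1/2$ and $\lambda+\rho<1$. Couple the stationary process between $\xi^\lambda$ and $\xi^\rho$, and take $d$ slightly larger than $|\rho-\lambda|$. Initially $A\le\varphi(\cdot-a)$ on $[0,N]$, with $a=-CN$.

As long as $a\le N-2\ell$, Lemma \ref{lem:front} lets us increase $a$ by $c_1\tau/2$ in each time step $\tau$, once we check the two boundary zones. On the last $4C_0\tau$ sites the bound extends because, up to $\tau^{2/3}$, the slope of $A$ is at most $|\rho-\lambda|<d$. On the first $4C_0\tau$ sites it is trivial if $a\le-\ell$, and it follows from the monotonicity of $A$ if $a\ge\ell$. When $a$ first exceeds $-\ell$, erase the $2\ell$ leftmost discrepancies. This lets us increase $a$ by $2\ell$, and it changes the process at no more than $2\ell$ sites at any later time.

At time $CN$, therefore, $\eta$ and $\xi^\lambda$ differ at no more than $4\ell$ sites. Donsker's theorem gives part (i).

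\subsection{The coexistence line}
Take $\xi^\lambda\le\eta\le\xi^\rho$ jointly stationary, and let $d=(\rho-\lambda)/2$. Call a discrepancy between $\xi^\lambda$ and $\xi^\rho$ \emph{full} if it is occupied in $\eta$, and \emph{empty} otherwise. Let $A(x)$ count the full ones in $[1,x]$, and let $B(x)$ count the empty ones in $(x,N]$. Put $n=B(0)$. The \emph{shock} $S$ is the position of the $n$th discrepancy, so $A(S)=B(S)$. The configuration is \emph{sorted} if $A(S)=0$. By conservation,
\begin{equation}\label{eq:skor}
n_t=n_0+W_t+K_t-K'_t .
\end{equation}
Here $W_t$ is the increment of $(h^\rho(0)-h^\lambda(0))/2$. The process $K$ counts exits of discrepancies between $\eta$ and $\xi^\lambda$ on the left, and $K'$ counts exits of those between $\eta$ and $\xi^\rho$ on the right.

\emph{Step 1: the shock is sharp.} Say that the width is at most $w$ if $A\le\varphi(\cdot-S+w)$ on $[0,S]$ and $B\le\varphi(S+w-\cdot)$ on $[S,N]$. This always holds with $w=CN$.

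Suppose that $w\ge2\ell$ and $10\ell\le S\le N-10\ell$. Within $C\tau$ of $S$ we have $A(x)-B(x)=2d(x-S)+O(\tau^{2/3})$. So each of the two bounds extends a distance $C\tau$ past $S$, at the cost of adding $C\tau^{2/3}$ to $w$. Let $k,k'$ be the increments of $K,K'$ in one time step. The currents of $\xi^\lambda$ and $\xi^\rho$ are equal, so by \eqref{eq:sup} the shock moves by $(k-k')/(2d)+O(\tau^{2/3})$. Apply Lemma \ref{lem:front} and its mirror image, and use $\varphi(z)-k\le\varphi(z-k/d)$. The new width is at most
\[
\max\{2\ell,\ w-(k+k')/(2d)-c_1\tau/2\}.
\]
Until $w=2\ell$, the front $S-w$ moves right and the front $S+w$ moves left. The boundary zones are handled as before. When a front comes within $\ell$ of its end of the segment, exchange the $2\ell$ leftmost full discrepancies with the $2\ell$ rightmost empty ones, or sort completely if $A(S)<2\ell$. This keeps $S$ and lowers $w$ by $2\ell$. It happens at most twice. Once $w=2\ell$, Lemma \ref{lem:front} forces $k=k'=0$.

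The following statements are therefore overwhelmingly likely, on the time grid $\tau\Z$ and over time spans up to $N^3$.
\begin{enumerate}[(a)]
\item A process restarted from any sorted configuration has no exits until its shock leaves $[10\ell,N-10\ell]$.
\item If $S$ has stayed in $[C\ell,N-C\ell]$ for the last $CN$ units of time, then $A(S)\le C\ell$.
\end{enumerate}
By \eqref{eq:sup} at the midpoint, $W$ moves by at most $N^{0.55}$ in time $CN$. If $S<N^{0.6}$, compare with the sorted configuration with shock at $N^{0.6}$. By (a), $S\le CN^{0.6}$ for the next $CN$ units of time. The same holds at the right end. So (b) gives
\begin{equation}\label{eq:sharp}
A(S)\le C\ell\ \text{ when }N^{0.7}\le S\le N-N^{0.7},\qquad A(S)\le N^{0.7}\ \text{ in all cases.}
\end{equation}

\emph{Step 2: the driving process is Brownian.} By Lemma \ref{lem:mono}(i), two processes with the same reservoirs stay within $\|h_0-h_0'\|_\infty+C\log N$ of each other in the mean. Hence the corrector
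\[
\lim_{t\to\infty}\bigl(\EE[h^r_t(0)-h^r_0(0)\mid\xi^r_0]-2r(1-r)t\bigr)
\]
has $L^4$ norm $O(\sqrt N)$. Up to such terms, $W$ is a martingale with stationary increments. By \eqref{eq:sup} and finite speed, its increments over a time $cN$ have $L^4$ norm $O(\sqrt N)$. So $\|W_t\|_4\le C\sqrt t$ for $t\ge N$, and $\operatorname{Var}W_t=\sigma_N^2t+O(\sqrt{tN})$ for some $\sigma_N\le C$.

We claim that $\sigma_N\ge c$. Raise the left reservoir densities of both $\xi^\lambda$ and $\xi^\rho$ by a small common parameter. The Fisher information of the marked clocks up to time $t$ is at most $Ct$. Let $J(\cdot,\cdot)$ be the stationary current. By particle--hole symmetry, the derivative of $\EE W_t/t$ tends as $t\to\infty$ to
\[
\partial_1J(\rho,\rho)-\partial_1J(\lambda,\lambda)=-(\partial_1+\partial_2)J(\lambda,\lambda)=-(1-2\lambda).
\]
The Cram\'er--Rao inequality proves the claim.

Now restart $(\xi^\lambda,\xi^\rho)$ from a fresh stationary sample every $N^{1.9}$ units of time. By Lemma \ref{lem:mono}(i), this changes $W$ by at most $N^{0.55}$ per block. The new blocks are independent and identically distributed. So along any subsequence on which $\sigma_N$ converges, $W_{N^2t}/N$ converges to a nondegenerate Brownian motion.

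\emph{Step 3: the shock is uniform.} Suppose that $S_s\ge\ep N$. By \eqref{eq:sharp}, $\eta_s$ is dominated by the sorted configuration with shock at $\ep N$, except at $N^{0.7}$ sites. By (a), $K$ grows by at most $N^{0.7}$ until $W$ has moved by $\ep dN$. The same holds for $K'$ if $S_s\le(1-\ep)N$. Thus in the limit \eqref{eq:skor} is the Skorokhod problem for $n_{N^2t}/(2dN)$ on $[0,1]$. Every limit is a stationary reflected Brownian motion. Hence $S/N\Rightarrow U$.

\emph{Step 4: independence.} Let $v=1-2\lambda$ and $x_1=N^{0.99}$. By \eqref{eq:T1} and finite speed, it is overwhelmingly likely that $h^\lambda_{t+s}(y+vs)-h^\lambda_t(y)$ is within $N^{0.34}$ of its mean for all $|t|\le CN$, $s\le cx_1$ and $y\in[x_1/2,N-x_1/2]$. We call this \emph{transport}.

At time $-2N/v$ start a copy $h'$ of $h^\lambda$ from a fresh stationary sample. Let it share only the clocks in the left third of the segment, and let $D=h^\lambda-h'$. During a time step $cx_1$, transport keeps $D(x_1)$ within $2N^{0.34}$ of the initial range of $D$ on $[0,x_1]$. By Lemma \ref{lem:mono}(i), with a free end at $x_1$, this range widens by at most $CN^{0.34}$ per step. It starts with length $O(\sqrt{x_1})$ in probability, and there are $O(N^{0.01})$ steps. So $D_t(x_1)$ varies by $o(\sqrt N)$ over $-2N/v\le t\le0$. By transport again, $\osc D_0=o(\sqrt N)$.

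In the same way, $h_0^\rho$ is approximated by a copy that shares only the clocks in the right third. The two copies and $S_{-2N/v}$ are independent, and $S_0-S_{-2N/v}=o(N)$. By \eqref{eq:sharp} and Step 3, with probability tending to one, $\eta$ equals $\xi^\lambda$ to the left of $S$ and $\xi^\rho$ to the right, except at $C\ell$ sites. Since $\lambda<1/2<\rho$, we also have $|\tau_N^*-S|\le C\ell$. Donsker's theorem gives part (ii).

\subsection{The maximal current phase}\label{sec:MC}
If $\lambda=\rho=1/2$, the stationary measure is Bernoulli. By symmetry we may therefore assume $\lambda>1/2\ge\rho$. Run the stationary process with $\min h_0\in\{0,1\}$, and use the rescaled variables of Section \ref{sec:comp}. Fix $T\ge1$. We use small parameters $\sigma,\delta$ and a large parameter $\su$. If $\rho<1/2$, put $I=[\delta,1-\delta]$ and $\sv=\su$. If $\rho=1/2$, put $I=[\delta,1]$ and $\sv=0$. We call a quantity \emph{small} if it tends to zero in probability as $N\to\infty$, then $(\su,\delta)\to(\infty,0)$, then $\sigma\to0$.

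\emph{Step 1: a priori bounds.} Comparison with the reservoirs $(1/2,1/2)$ shows that the stationary current is at least $1/4$. So $\EE\max_{I'}\fh(t,\cdot)$ is nondecreasing in $t$ for every interval $I'$. Proposition \ref{prop:growth} then gives, for large $N$,
\begin{equation}\label{eq:apriori}
\EE\osc_{I'}\fh(t,\cdot)\le C|I'|^{1/2},\qquad \EE|\fh(t+\sigma,y)-\fh(t,y)|\le C\sigma^{1/3}.
\end{equation}
It also shows that $\sup\fh$ over $t\le T+1$ is tight from above.

For the stationary process with reservoirs $(1/2,1/2)$, the increment $\fh(T+2,0)-\fh(0,0)$ has mean zero and a positive part of bounded mean. Hence it is tight. By Proposition \ref{prop:growth} and the strong Markov property, a very low value anywhere before time $T+1$ would make this increment very negative. So the infimum of that process is tight. By Lemma \ref{lem:mono}(i), a vertical shift of it is a lower bound for all processes considered below.

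\emph{Step 2: a continuous profile.} Divide $[0,1]$ into equal intervals of length between $\sigma^{2/3}/4$ and $\sigma^{2/3}/3$. Let $\psi$ be piecewise linear, with value at each grid point equal to the minimum of $\fh(0,\cdot)$ over the adjacent intervals. For fixed $\sigma$ these functions are tight in $C[0,1]$. Proposition \ref{prop:growth} and a union bound give
\begin{equation}\label{eq:psi}
\psi\le\fh(0,\cdot),\qquad \fh(\sigma,\cdot)\le\psi+\text{small}.
\end{equation}

\emph{Step 3: two TASEPs.} Let $L^\psi$ be the rescaled height at time $T$ of TASEP on $[0,1]$ with parameters $(\su,\sv)$, started from a lattice approximation of $\psi$. Let $M^\psi$ be the same for TASEP on $I$, with reservoirs $(1,0)$ if $\rho<1/2$ and $(1,1/2)$ otherwise. With common clocks, $L^\psi\le M^\psi$ on $I$. We claim that
\begin{equation}\label{eq:close}
\sup_{y\in I}\EE\bigl[M^\psi(y)-L^\psi(y)\bigr]\to0
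\end{equation}
as $N\to\infty$ and then $(\su,\delta)\to(\infty,0)$, uniformly for $\psi$ in a compact set.

By (F2), $N(J-1/4)$ for the first system converges to the mean of $z^2/16$ under the weight
\[
z^2e^{-z^2/4}\big/\bigl((\su^2+z^2)(\sv^2+z^2)\bigr),\qquad z>0 .
\]
As $\su\to\infty$ this tends to $3/8$ if $\sv=\su$, and to $1/8$ if $\sv=0$. By (F2), the second system has the same limits as $\delta\to0$.

The two stationary profiles also have a common limit. Indeed, the weight in (F1) describes a Brownian motion conditioned to stay positive, with exponentially weighted endpoints. As $\su\to\infty$ it tends to the excursion or the meander \cite{DIM}. The suprema of these profiles are uniformly integrable. This holds because the profiles are sandwiched between those for the reservoirs $(1/2,0)$ and $(1,1/2)$, to which the weighted form of \eqref{eq:cone} applies in dimension one.

The expectation in \eqref{eq:close} is nonnegative, is $2$-Lipschitz in $\psi$, and is unchanged by adding constants to $\psi$. The preceding two paragraphs show that its average over the limiting stationary profile tends to zero, uniformly in $y$. That law has full support among continuous functions vanishing at $0$. This proves \eqref{eq:close}.

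\emph{Step 4: the squeeze.} We claim that on an enlarged probability space there are copies $L$ of $L^\psi$ and $M$ of $M^\psi$ with
\begin{equation}\label{eq:squeeze}
\fh(T,\cdot)\ge L-\text{small}\ \text{ on }[0,1],\qquad \fh(T+\sigma,\cdot)\le M+\text{small}\ \text{ on }I .
\end{equation}
With probability close to one, a tight random continuous function can be approximated from either side by a tube from a fixed finite list. Proposition \ref{prop:comp} then applies conditionally on the tube.

For the lower bound, start the process with rates $p$ and parameters $(\su,\sv)$ from a thin tube just below $\psi$. Apply Lemma \ref{lem:mono}(i) and Proposition \ref{prop:comp}.

For the upper bound, fix a small error probability. By Step 1, choose $A$ so that $\fh\le A$ and the common lower bound exceeds $-A$. Take a continuous $\chi$ that equals $A+2$ at $\delta/2$ and $-A-2$ outside $(\delta/4,\delta)$. If $\rho<1/2$, give it a mirror bump near $1$. Split $[\sigma,T+\sigma]$ into steps of length $\Delta$.

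Let $\fh'$ evolve with rates $p$, parameters $(1,0)$, and the same clocks as $\fh$. Start it at time $\sigma$ from the majorant in \eqref{eq:psi}. At the beginning of each step, replace it by a sample from a tube lying between $\fh'\vee\chi+\sigma\Delta$ and $\fh'\vee\chi+2\sigma\Delta$. On $I$ these replacements add at most $2\sigma T$ in total, since $\fh'\ge-A>\chi$ there.

We check that $\fh'(\cdot,\delta/2)>A$ during each step. On $[\delta/4,\delta]$, compare $\fh'$ with a stationary process on $\Z$ of density $1/2$, conditioned to start between $\chi-1/2$ and $\chi$. By \eqref{eq:sup}, the latter moves by less than $1/2$ during the step, except with probability $C_{A,\delta}\exp(-\Delta^{-c})$. It then stays below $-A$ at both ends and above $A+1$ at $\delta/2$. Lemma \ref{lem:mono}(i) gives the assertion. The total error probability vanishes as $\Delta\to0$. The same holds at $1-\delta/2$ if $\rho<1/2$.

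Using these points as free ends, Lemma \ref{lem:mono}(i) gives $\fh\le\fh'+o(1)$ on $I$ throughout. By Proposition \ref{prop:comp}, each of the finitely many steps of $\fh'$ can be coupled within $o(1)$ to a TASEP step, with TASEP clocks independent of the past. Let $M$ use these clocks. Its ends grow at least as fast as the corresponding sites of the larger TASEP. Induction over the steps gives the upper bound in \eqref{eq:squeeze}.

\emph{Step 5: conclusion.} Fix $y\in(0,1)$. By \eqref{eq:apriori} and \eqref{eq:squeeze}, the variables
\[
L(y),\qquad\fh(T,y),\qquad\fh(T+\sigma,y),\qquad M(y)
\]
are in increasing order up to small errors. The middle two are tight. The outer two have asymptotically the same law, by \eqref{eq:close}. So all their differences are small.

By (F3), the configuration of $M$ is within total variation distance $\ep_T$ of stationarity, where $\ep_T\to0$ as $T\to\infty$. The configuration of $L$ is sandwiched between TASEPs with reservoirs $(1/2,0)$ and $(1,1/2)$, to which (F3) also applies. By (F1), outside an event of probability $C\ep_T$, both $L$ and $M$ are therefore asymptotically equicontinuous, uniformly in $\sigma,\delta,\su$.

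Now take a fine fixed grid. At time $T+\sigma$, the upper bound in \eqref{eq:squeeze} prevents $\fh$ from rising appreciably above its values at neighboring grid points. At time $T$, the lower bound prevents it from falling appreciably below them. By stationarity both statements hold at time $T+\sigma$. Outside $I$ the oscillation is small by \eqref{eq:apriori}. So the law of the stationary profile is, in the limit, within Prokhorov distance $C\ep_T$ of the excursion or meander law in (F1). Let $T\to\infty$. Since $H_N(t)-\lfloor Nt\rfloor/2=(h(0)-h(\lfloor Nt\rfloor))/2$, this proves part (iii). \qed

\end{document}
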